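# Symbolic fiber cones: the Dao–Montaño conjecture and questions of Cutkosky and Nguyen–Trung

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dao and Montaño conjectured that the symbolic analytic spread of an ideal is at most the dimension of the ring. We show that it can be exponential in the dimension, even for prime ideals in polynomial rings. The known upper bound is also exponential. We then construct a divisorial valuation on a four-dimensional regular local ring whose fiber cone has infinitely many minimal primes, answering a question of Cutkosky. Finally, we show that symbolic depth functions need not be eventually periodic, answering a question of Nguyen and Trung, and that Cohen–Macaulayness of all symbolic powers is undecidable.

## 1. Introduction

For an ideal $I$ in a Noetherian local ring $(R,\mathfrak m)$, let $I^{(n)}=\bigcap_{\mathfrak p\in \operatorname{Min} I}(I^nR_{\mathfrak p}\cap R)$. The *symbolic fiber cone* and the *symbolic analytic spread* are
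$$\mathcal F(I)=\bigoplus_{n\ge0} I^{(n)}/\mathfrak mI^{(n)},\qquad s\ell(I)=\inf\{t:\mu(I^{(n)})=O(n^{t-1})\},$$
where $\mu$ is the minimal number of generators. In a polynomial ring, $\mathfrak m$ denotes the ideal of the variables, and $\mu$, $\mathcal F$, $s\ell$ and depth are computed at $\mathfrak m$.

If $P$ is a nonzero prime in a regular ring, then $P^{(n)}=\{f:\operatorname{ord}_Pf\ge n\}$. This is the divisorial filtration of a single divisorial valuation.

For ordinary powers, $\mu(I^n)=O(n^{\dim R-1})$, the fiber cone has finitely many minimal primes, and $\operatorname{depth}R/I^n$ stabilizes. We show that the proposed symbolic analogues of all three statements fail.

### Number of generators

Dao and Montaño conjectured that $s\ell(I)\le\dim R$ [DM, Conjecture 5.1]. This holds when the symbolic Rees algebra is Noetherian. Under mild hypotheses, Dutta [Du] bounded $s\ell(I)$ when $\dim R/I\le2$, and [DM] proves $s\ell(I)\le\ell(I)+1$ when $\dim R/I\le 3$. Here $\ell(I)$ is the usual analytic spread.

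Recently Montaño [Mo] proved that $s\ell(I)$ is finite for rings essentially of finite type over a field, and restated the conjecture as open. In $N$ variables, his proof gives $s\ell(I)\le N2^{N+1}+1$.

**Theorem A.** *Let $k$ be algebraically closed, of any characteristic, and let $r\ge0$. There are a prime $P\subset\mathfrak m$ in a polynomial ring in $3r+22$ variables over $k$, and a constant $c>0$, such that*
$$\mu(P^{(n)})\ge c\,n^{3^r}\qquad\text{for all }n\ge1.$$
*With one more variable, $P$ can be taken homogeneous.*

For $r=4$ this gives $s\ell(P)\ge82$ in a regular local ring of dimension $34$. So the conjecture is false, as are the stronger inequalities proposed in [DM, Questions 5.2 and 5.3].

Let $\sigma(N)$ be the supremum of $s\ell(P)$ over primes of $k[x_1,\dots,x_N]_{\mathfrak m}$. For $N\ge22$, Theorem A and [Mo] give
$$3^{\lfloor (N-22)/3\rfloor}<\sigma(N)\le N2^{N+1}+1.$$
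Thus $\sigma(N)=2^{\Theta(N)}$. In contrast, the Krull dimension of $\mathcal F(P)$ is at most $N$ [CS, Lemma 3.6].

Herzog, Hoa and Trung [HHT] asked whether $\operatorname{reg}I^{(n)}$ grows linearly. The recent preprint [Reg] gives a negative answer in five variables. (I have seen only part of that preprint, and I claim no novelty for superlinear growth itself.) Theorem A shows that the exponent of growth can be exponential in the number of variables.

**Corollary.** *For $N=3r+23$ there are a homogeneous prime $P$ in $N$ variables and $c'>0$ such that, for every $n$, the ideal $P^{(n)}$ has a minimal generator of degree at least $c'n^{3^r/N}$. In particular, $\operatorname{reg}P^{(n)}\ge c'n^{3^r/N}$.*

### Components

Russo and Cutkosky proved that the Proj of the Rees algebra of a divisorial filtration on a two-dimensional normal excellent local ring is Noetherian; see [Cu, Theorem 1.1]. In [Cu], Cutkosky shows that this fails in dimension three. He also constructs a non-divisorial filtration whose fiber cone has infinitely many minimal primes, and asks whether a divisorial filtration on a normal excellent local ring can have this property.

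**Theorem B.** *Let $k$ be algebraically closed. There is a height two prime $P$ in $k[x_1,\dots,x_4]_{\mathfrak m}$ such that $\mathcal F(P)$ has infinitely many minimal primes. Moreover, the closed fiber of $\operatorname{Proj}\bigoplus_n P^{(n)}$ has infinitely many irreducible components.*

### Depth

Nguyen and Trung [NT] proved that every eventually periodic positive function is a symbolic depth function. They asked whether the symbolic depth function of a homogeneous ideal can fail to be eventually periodic.

**Theorem C.** *Let $k$ be any field of characteristic zero.*

1. *There is a homogeneous primary ideal $Q$ in $S=k[x_1,\dots,x_{12}]$ such that $\operatorname{depth}S/Q^{(n)}$ is $1$ if $n$ is a perfect square and $2$ otherwise.*
2. *No algorithm decides, given a homogeneous primary ideal $Q$ in a polynomial ring $S$ over $\mathbb Q$, whether $S/Q^{(n)}$ is Cohen–Macaulay for all $n\ge1$.*

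### Method

Theorem A rests on the following transfer theorem. The number of added variables does not depend on the matrices.

**Theorem D.** *Let $k$ be algebraically closed, let $A=k[x_1,\dots,x_\rho]$ with $\rho\ge2$, and let $B_0,B_1,B_2$ be $p\times m$ matrices over $A$. Put*
$$\mathcal K_n=\ker(B_0+x_1^nB_1+x_2^nB_2)\subset A^m.$$
*There are a prime $P\subset\mathfrak m$ in a polynomial ring in $\rho+16$ variables, and $c>0$, with $\mu(P^{(n)})\ge c\,\mu(\mathcal K_n)$ for all $n\ge1$.*

Several classical ideas enter the proofs. The use of points on a plane cubic goes back to Rees, Nagata and Zariski. Roberts [Ro] used an analytically reducible prime to study symbolic powers. The reuse of variables in §5 is modelled on Mayr–Meyer [MM]. Encoding Diophantine equations by Euler operators, as in §6, is familiar from differential algebra [DL].

We leave open Cutkosky's question in dimension three, and Theorem C for prime ideals. In §§2–5, $k$ is algebraically closed.

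## 2. From radical ideals to prime ideals

**Lemma 2.1.** *Let $I\subset\mathfrak m$ be a radical ideal of $S=k[z_1,\dots,z_N]$ such that all components of $V(I)$ have the same dimension $d$, with $1\le d<N$. There are a prime $P\subset\mathfrak m$ and a $k$-automorphism of $\widehat S=k[[z]]$ carrying $I\widehat S$ to $P\widehat S$. In particular, $\operatorname{ht}P=\operatorname{ht}I$ and $\mathcal F(P)\cong\mathcal F(I)$ as graded algebras.*

*Proof.* We project to a hypersurface and perturb its equation, in the style of Tougeron's implicit function theorem.

Choose general linear coordinates, and put $w=z_{d+1}$ and $T_0=k[z_1,\dots,z_d,w]$. By generic projection:

- $I\cap T_0=(f)$, where $f$ is coprime to $f_w=\partial f/\partial w$;
- $S/I$ is finite over $T_0/(f)$ and has the same total ring of fractions;
- the origin is the only point of $V(I)$ over the origin.

Let $T$ be the localization of $T_0$ at the origin. Then $O=(S/I)_{\mathfrak m}$ is finite over $T/(f)$. Choose $h=f_wh_1\in T_0$, coprime to $f$, with $h(0)=0$ and $hO\subset T/(f)$. Let $J\subset T$ be the preimage of $hO$. Then
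$$h\in J,\qquad O=h^{-1}J\cdot T/(f).$$

Put $g=f+h^3\ell$, where $\ell$ is a general affine-linear polynomial. The graph of $f/h^3$ over $\{h\ne0\}$ is smooth and irreducible of dimension at least two. By Bertini's theorem, its general hyperplane section is integral. Since $g$ is coprime to $h$, it follows that $g$ is irreducible. Also $g(0)=0$.

Taylor expansion gives a polynomial $q\in T_0[\eta]$ with
$$f(z_1,\dots,z_d,w+h^2\eta)-g=f_wh^2\bigl(\eta+hh_1\eta^2q(\eta)-h_1\ell\bigr).$$
By Hensel's lemma, the last factor has a root $\eta\in\widehat T$. The substitution $w\mapsto w+h^2\eta$ is an automorphism $\phi$ of $\widehat T$ with $\phi(f)=g$ and $\phi\equiv\mathrm{id}\pmod{h^2}$. Hence $\phi(h)$ is a unit multiple of $h$. Since $h\in J$, we get $\phi(J\widehat T)=J\widehat T$.

Consider the finite $T$-module
$$O'=h^{-1}J\cdot T/(g)\subset (T/(g))_h.$$
The ring isomorphism $(\widehat T/(f))_h\to(\widehat T/(g))_h$ induced by $\phi$ carries $O\otimes_T\widehat T$ onto $O'\otimes_T\widehat T$. By faithful flatness, $O'$ is closed under multiplication. So $O'$ is a local domain, finite over $T$, with $\widehat{O'}\cong\widehat O$.

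The algebra $O'/\mathfrak m_TO'\cong O/\mathfrak m_TO$ is generated by $N-d-1$ nilpotent elements. By Nakayama's lemma, their lifts generate $O'$ as a $T$-algebra. Therefore $O'\cong(S/P)_{\mathfrak m}$ for a prime $P$, and $\widehat S/I\widehat S\cong\widehat S/P\widehat S$. A $k$-isomorphism between quotients of the same power series ring lifts to an automorphism of that ring.

Finally, symbolic powers commute with completion here, because the formal fibers of $S_{\mathfrak m}$ are regular. This gives the isomorphism of fiber cones. ∎

## 3. Proof of Theorem B

Choose a pencil of plane cubics with nine distinct base points $p_1,\dots,p_9$ and all members integral. A general pencil works, since the non-integral cubics have codimension two. Let $\mathfrak p_i\subset k[X,Y,Z]$ be the ideal of $p_i$. Let $\ell$ be a linear form vanishing at $p_9$ and at no other $p_i$. In $S=k[X,Y,Z,t]$, put
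$$I=\mathfrak p_1S\cap\dots\cap\mathfrak p_9S\cap(\ell,t).$$
By Lemma 2.1, it suffices to prove the assertions for $\mathcal F(I)$.

Let $W$ be the blowup of the nine points, with line class $H$ and exceptional curves $E_i$. The class $F=3H-\sum E_i=-K_W$ defines a fibration $W\to\mathbb P^1$ with integral fibers.

For $0\le j\le n$, the elements of $I^{(n)}$ of $t$-degree $j$ and total degree $n+d$ are the products $t^j\ell^{n-j}g$ with $g\in H^0(W,L)$, where
$$L=dH-n(E_1+\dots+E_8)-jE_9.$$
This identification respects multiplication. The corresponding graded piece of $\mathcal F(I)$ is
$$\frac{H^0(L)}{H^0(H)\cdot H^0(L-H)+\ell\cdot H^0(L-H+E_9)}.\tag{1}$$

For $i\ge1$, put $n_i=4i^2+3i$ and
$$C_i=E_9-i(H-3E_9)+n_iF=(3n_i-i)H-n_i(E_1+\dots+E_8)-(4i^2-1)E_9.$$
Direct computation gives
$$C_i^2=-1,\qquad C_i\cdot F=1,\qquad (C_i-C_l)^2=-8(i-l)^2.$$
Since $(K_W-C_i)\cdot F<0$, Riemann–Roch shows that $C_i$ is effective. An effective representative consists of a section of the fibration and $b\ge0$ fibers. Its square is $-1+2b$, so $b=0$. Thus $C_i$ is a $(-1)$-curve. Let $f_i\in\mathcal F(I)_{n_i}$ be the class of its equation.

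**Each $f_i$ is non-nilpotent.** For $b\ge1$ we have $h^0(bC_i)=1$, while $H$ and $H-E_9$ both move. So for $L=bC_i$ the denominator in (1) is zero, and $f_i^b\ne0$.

**The product $f_if_l$ is nilpotent if $|i-l|\ge2$.** We claim that $D=C_i+C_l$ is ample. We have
$$D\cdot C_i=D\cdot C_l=4(i-l)^2-2>0,$$
so $D$ is nef and $D^2>0$.

Suppose $D\cdot\Gamma=0$ for an integral curve $\Gamma$. The Hodge index theorem gives $\Gamma^2<0$. Thus $\Gamma$ is not a fiber, and adjunction gives $\Gamma^2=-1$ and $\Gamma\cdot F=1$. The classes $C_i-\Gamma$ and $\Gamma-C_l$ then have square $-2$. They lie in $F^\perp$, where the intersection form is negative semidefinite. The triangle inequality gives $-(C_i-C_l)^2\le8$, a contradiction. So $D$ is ample by Nakai's criterion.

Apply Serre vanishing to the kernel of $H^0(H)\otimes\mathcal O_W\to\mathcal O_W(H)$. It gives $H^0(bD)=H^0(H)\cdot H^0(bD-H)$ for large $b$. By (1), $(f_if_l)^b=0$.

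For each even $i$, choose a minimal prime $\mathfrak q_i$ of $\mathcal F(I)$ not containing $f_i$. It contains $f_l$ for every other even $l$, so these primes are distinct. They are homogeneous and do not contain the irrelevant ideal. Hence they give infinitely many irreducible components of $\operatorname{Proj}\mathcal F(I)$. ∎

## 4. Proof of Theorem D

The first step produces the coefficient $x^n$ from a fixed configuration of points.

**Lemma 4.1.** *There are finite sets $\Pi,\Pi_0,\Pi_1\subset\mathbb P^2(k(x))$ with the following properties for every $n\ge1$. For $\epsilon\in\{0,1\}$, let $G_\epsilon(n)$ be the $k[x]$-module of forms of degree $3n+1$ in $k[x][X,Y,Z]$ that have multiplicity at least $n$ on $\Pi$ and vanish on $\Pi_\epsilon$.*

(a) *Over any extension of $k(x)$, a nonzero form of multiplicity at least $n$ on $\Pi$ has degree at least $3n$.*

(b) *Every $s\in G_\epsilon(n)$ satisfies $s(0,1,0)=x^{\epsilon n}s(1,0,0)$.*

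(c) *Some $s\in G_\epsilon(n)$ has $s(1,0,0)\neq0$.*

*Proof.* Choose distinct $\theta_1,\theta_2,\theta_3\in k\setminus\{0,1\}$ with product $1$. Put
$$g(U,V)=\prod_i(U+\theta_iV),\qquad \tilde g(U,V)=(U+x\theta_1V)(U+\theta_2V)(U+\theta_3V).$$
Let $\Pi$ consist of the nine points on the coordinate triangle given by
$$Z=\tilde g(X,Y)=0,\qquad Y=g(X,Z)=0,\qquad X=g(Y,Z)=0.$$
Let $\Pi_1=\{(1:-1:0)\}$ and $\Pi_0=\{(1:0:-1),(0:1:-1)\}$.

(a) A form of degree less than $3n$ with these multiplicities vanishes on all three sides. Divide it by $XYZ$ and use induction on $n$.

(b) If $s\in G_1(n)$, then $s|_{Z=0}$ is a scalar multiple of $\tilde g(X,Y)^n(X+Y)$. If $s\in G_0(n)$, then $s|_{Y=0}$ and $s|_{X=0}$ are scalar multiples of $g(X,Z)^n(X+Z)$ and $g(Y,Z)^n(Y+Z)$. Evaluating at the vertices gives the claim.

(c) Work over $k(x)$ and blow up $\Pi$. Let $H$ be the line class, let $\Delta$ be the strict transform of the triangle, and put $D_n=H+n\Delta$. The sections of $D_n$ are the forms of degree $3n+1$ with multiplicity at least $n$ on $\Pi$.

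The bundle $\mathcal O_\Delta(D_n)$ has degree one on each side. So its sections correspond to arbitrary values at the three nodes, and its $H^1$ vanishes. The sequence
$$0\to\mathcal O(D_{n-1})\to\mathcal O(D_n)\to\mathcal O_\Delta(D_n)\to0$$
and $H^1(\mathcal O(H))=0$ give $H^1(\mathcal O(D_n))=0$ for all $n\ge0$. Restriction to $\Delta$ is therefore surjective, and we may prescribe the values of a section at $(1,0,0)$, $(0,1,0)$, $(0,0,1)$.

The values $1,x^n,0$ force $s|_{Z=0}=\tilde g^n\cdot(X+Y)$, so $s$ vanishes on $\Pi_1$. Likewise, the values $1,1,1$ force $s$ to vanish on $\Pi_0$. Now clear denominators. ∎

We now prove Theorem D. Let $K=\operatorname{Frac}A$ and put $x_0=1$.

### Step 1. A module of forms mapping onto $\mathcal K_n$

Take two planes with coordinate triples $\mathbf X_1,\mathbf X_2$. In the $i$-th plane, place the configuration of Lemma 4.1 with $x=x_i$. Each point in either plane defines a height two linear prime of $K[\mathbf X_1,\mathbf X_2]$. Let $\mathfrak a$ be the intersection of the eighteen primes coming from the two copies of $\Pi$.

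For $\tau=0,1,2$, let $(\epsilon_1,\epsilon_2)$ be $(0,0),(1,0),(0,1)$ respectively. Let $\mathfrak c_\tau$ be the intersection of the primes coming from $\Pi_{\epsilon_1}$ in the first plane and $\Pi_{\epsilon_2}$ in the second. Put
$$U_\tau=A[\mathbf X_1,\mathbf X_2]_{(3n+1,3n+1)}\cap\mathfrak a^{(n)}\cap\mathfrak c_\tau.$$

The module $G_\epsilon(n)$ is a direct summand of the module of all forms of degree $3n+1$, since the quotient is torsion-free over the PID $k[x]$. Consequently
$$U_\tau=\bigl(G_{\epsilon_1}(n)\otimes_{k[x_1]}A\bigr)\otimes_A\bigl(G_{\epsilon_2}(n)\otimes_{k[x_2]}A\bigr).$$
Indeed, both sides are saturated submodules of the module of biforms, and they have the same $K$-span.

Put $o=((1,0,0),(1,0,0))$ and $o'=((0,1,0),(0,1,0))$. By this description and Lemma 4.1:

- evaluation at $o$ maps $U_\tau$ onto a nonzero *principal* ideal $h_\tau A$;
- $s(o')=x_\tau^n\,s(o)$ for all $s\in U_\tau$.

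Define
$$\mathcal E_n=\Bigl\{(\mathbf s_0,\mathbf s_1,\mathbf s_2)\in U_0^m\oplus U_1^m\oplus U_2^m:\ \mathbf s_0(o)=\mathbf s_1(o)=\mathbf s_2(o),\ \ \sum_\tau B_\tau\mathbf s_\tau(o')=0\Bigr\}.$$
Let $h=\operatorname{lcm}(h_0,h_1,h_2)$, which may depend on $n$. The map $\mathcal E_n\to A^m$ given by $\mathbf s_0(o)$ has image $hA^m\cap\mathcal K_n=h\mathcal K_n\cong\mathcal K_n$. Therefore
$$\mu(\mathcal E_n)\ge\mu(\mathcal K_n).\tag{2}$$

Relabel the entries of the triple as $s_1,\dots,s_M$, with $s_\nu\in U_{\tau(\nu)}$. The equations of $\mathcal E_n$ take the form
$$\sum_{\nu=1}^M a_{\kappa\nu}s_\nu(o_\kappa)=0\qquad(1\le\kappa\le L),\tag{3}$$
where $a_{\kappa\nu}\in A$ and $o_\kappa\in\{o,o'\}$ are independent of $n$.

### Step 2. Encoding the tuple as one polynomial

Choose distinct $\lambda_1,\lambda_2,\ldots\in k$ and new variables $u_0,u_1,v_0,v_1$. The forms
$$\ell_\nu=\prod_{1\le\nu'\le M,\ \nu'\neq\nu}(u_1-\lambda_{\nu'}u_0)$$
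are a basis of $k[u_0,u_1]_{M-1}$, and $\ell_\nu(0,1)=1$.

For each $\nu$, choose a form $g_\nu\in A[v_0,v_1]$ of degree $L+1$ such that:

- $g_\nu(1,\lambda_\kappa)=a_{\kappa\nu}$ for $1\le\kappa\le L$;
- the coefficient of $v_1^{L+1}$ lies in $k^*$;
- $g_\nu$ is squarefree over $K$.

To see that this is possible, let $g^0\in A[v]$ be the Lagrange interpolant, and put $\pi=\prod_{\kappa\le L}(v-\lambda_\kappa)$ and $\varphi=g^0/\pi$. Consider $g^0+(c_0+c_1v)\pi$ for $(c_0,c_1)\in\overline K^2$. A multiple root at some $\lambda_\kappa$ confines $(c_0,c_1)$ to a line. A multiple root $v$ elsewhere forces $(c_0,c_1)=(v\varphi'(v)-\varphi(v),-\varphi'(v))$. So the bad pairs lie in a proper closed subset. Since $k^2$ is dense in $\overline K^2$, there is a good pair in $k^2$ with $c_1\ne0$. Homogenize the resulting polynomial.

In $K[\mathbf X_1,\mathbf X_2,u,v]$, let $\mathfrak b$ be the intersection of the following radical ideals, over all $\nu$ and $\kappa$:

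1. $(u_1-\lambda_\nu u_0,\ g_\nu)$, of pure height $2$;
2. $(u_1-\lambda_\nu u_0)+\mathfrak c_{\tau(\nu)}$, of pure height $3$;
3. the ideal of the point $(o_\kappa,(0:1),(1:\lambda_\kappa))$ of $\mathbb P^2\times\mathbb P^2\times\mathbb P^1\times\mathbb P^1$, of height $6$.

Extend $\mathfrak a$ to this ring. Neither $\mathfrak a$ nor $\mathfrak b$ depends on $n$.

Let $\Psi\in A[\mathbf X_1,\mathbf X_2,u,v]$ have multidegree $\mathbf d_n=(3n+1,3n+1,M-1,L+1)$. Expand it in the basis $\ell_\nu$. Setting $u_1=\lambda_\nu u_0$ isolates the $\nu$-th term. So $\Psi$ lies in all the ideals of type 1 exactly when
$$\Psi=\sum_\nu s_\nu\,\ell_\nu\, g_\nu\qquad\text{with }s_\nu\in K[\mathbf X_1,\mathbf X_2].$$
Comparing coefficients of $v_1^{L+1}$ shows that the $s_\nu$ then have coefficients in $A$. For such a $\Psi$:

- it lies in $\mathfrak a^{(n)}$ exactly when every $s_\nu$ does;
- it lies in the ideals of type 2 exactly when $s_\nu\in\mathfrak c_{\tau(\nu)}$ for all $\nu$;
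- it lies in the ideals of type 3 exactly when (3) holds.

Hence, as $A$-modules,
$$\mathcal E_n\cong A[\mathbf X_1,\mathbf X_2,u,v]_{\mathbf d_n}\cap\mathfrak a^{(n)}\cap\mathfrak b.\tag{4}$$

### Step 3. Passing to symbolic powers of one ideal

Let $S=A[\mathbf X_1,\mathbf X_2,u,v,t,z_1,\dots,z_5]$, a polynomial ring in $\rho+16$ variables. In $S\otimes_AK$, consider the primes
$$(\mathfrak p,z_1,\dots,z_5)\quad(\mathfrak p\in\operatorname{Min}\mathfrak a),\qquad (\mathfrak q,t,z_1,\dots,z_{6-\operatorname{ht}\mathfrak q})\quad(\mathfrak q\in\operatorname{Min}\mathfrak b).$$
All have height $7$. Each is a complete intersection, generated by linear forms and at most one irreducible binary form.

Let $I\subset S$ be the contraction of their intersection. It is radical, of pure height $7$, and contained in $\mathfrak m$. Moreover, $I^{(n)}$ is the contraction of the intersection of their $n$-th powers.

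Grade $S$ by the degrees in $\mathbf X_1,\mathbf X_2,u,v,t,z$, with $A$ in degree zero. For $\Psi$ not involving $t$ or $z$, we have
$$t^{n-1}\Psi\in I^{(n)}\iff\Psi\in\mathfrak a^{(n)}\cap\mathfrak b.$$
By (4), $\mathcal E_n$ is the component of $I^{(n)}$ of degree $(\mathbf d_n,n-1,0)$.

Localize $A$ at the origin. By the graded Nakayama lemma, $I^{(n)}$ is now generated by $\mu(I^{(n)})$ homogeneous elements. Their monomial multiples of degree $(\mathbf d_n,n-1,0)$ generate $\mathcal E_n$.

A generator that has such a multiple has $z$-degree zero, so it lies in the extension of $\mathfrak a^{(n)}$. By Lemma 4.1(a), it has degree at least $3n$ in each $\mathbf X_i$. It therefore has at most $3\cdot3\cdot M(L+2)$ monomial multiples of the required degree. With (2), this gives
$$\mu(\mathcal K_n)\le\mu(\mathcal E_n)\le 9M(L+2)\,\mu(I^{(n)}).$$
Lemma 2.1 replaces $I$ by a prime with the same symbolic fiber cone. ∎

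## 5. Proof of Theorem A

By a *system* over a polynomial ring $A$ containing $x_1,x_2$, we mean finitely many homogeneous linear equations with coefficients $b_0+x_1^nb_1+x_2^nb_2$, where the $b_i\in A$ are independent of $n$. The solution modules of systems are the modules $\mathcal K_n$ of Theorem D.

Let $W_0=\{x_1,x_2\}$, and let $W_{r+1}$ consist of $W_r$ and three new variables.

**Lemma 5.1.** *Let $\Lambda$ be a polynomial ring over $k$ in variables outside $W_r$, and let $y\in\Lambda$. There is a system $\Sigma_r(y)$ over $\Lambda[W_r]$, with two distinguished unknowns $\alpha,\beta$, such that the following hold for every $n\ge1$, where $e=n^{3^r}$.*

(i) *For every $\alpha\in\Lambda$, the pair $(\alpha,y^e\alpha)$ extends to a solution.*

(ii) *Every solution satisfies $\beta\equiv y^e\alpha$ modulo the ideal $(W_r)$.*

*Proof.* For $r=0$, use the equation
$$x_1^n\alpha-x_2^n\beta=(x_1-yx_2)\gamma.$$
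Property (i) holds because $x_1-yx_2$ divides $x_1^n-y^nx_2^n$. For (ii), substitute $x_1=yx_2$, cancel $x_2^n$, and set $x_2=0$.

Assume the lemma for $r$ and all $\Lambda$. Write $W_{r+1}=W_r\cup\{u,v,w\}$, $\Lambda'=\Lambda[u,v,w]$ and $e=n^{3^r}$. Consider the equation
$$(uw)^e\alpha-(u^2)^e\beta=(v-y^eu)\gamma+(u^ew-uv^e)\gamma'.\tag{5}$$
Replace each of the five products
$$(uw)^e\alpha,\quad (u^2)^e\beta,\quad y^e\gamma,\quad u^e\gamma',\quad v^e\gamma'$$
by a new unknown. Tie it to the corresponding old unknown by a copy of $\Sigma_r(uw)$, $\Sigma_r(u^2)$, $\Sigma_r(y)$, $\Sigma_r(u)$ or $\Sigma_r(v)$ respectively, over $\Lambda'[W_r]$. The five copies have separate auxiliary unknowns but use the same variables $W_r$. This defines $\Sigma_{r+1}(y)$.

By induction, every solution of (5) in $\Lambda'$ extends to a solution of $\Sigma_{r+1}(y)$. Conversely, every solution of $\Sigma_{r+1}(y)$ reduces modulo $(W_r)$ to a solution of (5) in $\Lambda'$.

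For (i), take $\beta=y^{e^3}\alpha$. The left side of (5) is $u^e(w^e-y^{e^3}u^e)\alpha$, which is a multiple of $u^e(w-y^{e^2}u)$. The latter is congruent to $u^ew-uv^e$ modulo $v-y^eu$. So suitable $\gamma,\gamma'\in\Lambda'$ exist.

For (ii), substitute $v=y^eu$ and $w=y^{e^2}u$ in (5). The right side vanishes. Cancel $u^{2e}$ and set $u=0$. This gives $\beta\equiv y^{e^3}\alpha$ modulo $(W_{r+1})$. Since $e^3=n^{3^{r+1}}$, the induction is complete. ∎

*Proof of Theorem A.* Take $\Lambda=k[a,b,c,d]$ and $A=\Lambda[W_r]$, which has $3r+6$ variables. With $e=n^{3^r}$, consider
$$a^e\alpha-b^e\beta=(ad-bc)\gamma.$$
Turn this into a system by using $\Sigma_r(a)$ and $\Sigma_r(b)$ as above, and let $\mathcal K_n$ be its solution module.

Put $\overline\Lambda=A/(W_r,ad-bc)$. By Lemma 5.1, taking the class of $\alpha$ maps $\mathcal K_n$ onto the ideal $(b^e):a^e$ of $\overline\Lambda$. Identify $\overline\Lambda$ with $k[sp,sq,tp,tq]$ via $(a,b,c,d)=(sp,sq,tp,tq)$. The colon ideal consists of the elements divisible by $q^e$ in $k[s,t,p,q]$. It is therefore $(b,d)^e\overline\Lambda$, which needs $e+1$ generators. Hence
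$$\mu(\mathcal K_n)\ge n^{3^r}+1.$$
Theorem D now gives the required prime $P$ in $3r+22$ variables.

Let $P^h$ be the homogenization of $P$, which is again prime. Dehomogenization maps $(P^h)^{(n)}$ onto $P^{(n)}$. So $\mu((P^h)^{(n)})\ge\mu(P^{(n)})$. ∎

The Corollary follows because an ideal in $N$ variables generated in degrees at most $D$, with $D\ge1$, needs at most $(D+1)^N\le(2D)^N$ generators.

## 6. Proof of Theorem C

Here $k$ is any field of characteristic zero, and $\mathbb N=\{0,1,2,\dots\}$.

**Proposition 6.1.** *Let $M(\alpha)=M_0+\sum_{i=1}^q\alpha_iM_i$, where the $M_i$ are $p\times p$ integer matrices. One can compute a homogeneous primary ideal $Q$, in a standard graded polynomial ring $S$ in $2+2q+3p$ variables, such that $\dim S/Q=2$ and*
$$\operatorname{depth}S/Q^{(n)}=\begin{cases}1&\text{if }\det M(\alpha)=0\text{ for some }\alpha\in\mathbb N^q\text{ with }|\alpha|=4n-1,\\ 2&\text{otherwise.}\end{cases}$$

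*Proof.* **Construction.** Let $A=k[a,b]$, $K=k(a,b)$, and
$$S=A[z_i,f_i,e_j,g_j,h_j:\ 1\le i\le q,\ 1\le j\le p].$$
For now, give $A$ degree zero and the other variables degree one.

Let $N=N'\oplus N''$, where $N'$ and $N''$ are free $A[z]$-modules on degree one generators $\omega_1,\dots,\omega_q$ and $\nu_1,\dots,\nu_p$. The matrices $M_i$ act on $N''$. Make $N$ a graded $S$-module by letting all $f_i,g_j,h_j$ act as zero and setting
$$e_jN''=0,\qquad e_j\omega_i=z_iM_i\nu_j.$$
The operators $e_j$ commute, since all their products vanish. Define an $A$-linear derivation $\delta:S\to N$ of degree zero by
$$\delta z_i=\omega_i,\quad\delta e_j=M_0\nu_j,\quad\delta f_i=a\omega_i,\quad\delta g_j=a\nu_j,\quad\delta h_j=b\nu_j.$$

Put $Q=(\ker\delta)_4\oplus S_{\ge5}$. The ring $S/Q$ is finite and torsion-free over $A$. So $Q$ is primary to $S_+$, and $\dim S/Q=2$. Also $Q^{(n)}=Q^nS_K\cap S$, where $S_K=S\otimes_AK$.

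**The symbolic powers.** We claim that
$$Q^{(n)}=(\ker\delta)_{4n}\oplus S_{>4n}.\tag{6}$$
It suffices to prove the corresponding formula for $Q^nS_K$. The inclusion $\subset$ holds because $\ker\delta$ is a ring.

For the reverse inclusion, let $B\subset S_K$ be the $K$-algebra generated by
$$\tilde z_i=z_i-f_i/a,\qquad\tilde e_j=e_j-M_0g_j/a,\qquad\tilde h_j=h_j-bg_j/a.$$
Here the matrices act on the $g_j$ as they do on the $\nu_j$. Then $S_K=B[f,g]$, and $\delta$ kills both $B$ and $(f,g)^2$. So over $K$,
$$\ker\delta=B\oplus\mathcal R\oplus(f,g)^2,$$
where $\mathcal R$ is the kernel of the $B$-linear map $\delta:\bigoplus Bf_i\oplus\bigoplus Bg_j\to N\otimes_AK$.

By the definition of $N$, the $B$-module $\mathcal R$ is generated by the quadrics
$$\tilde h_jf_i,\qquad\tilde h_jg_l,\qquad\tilde e_jg_l,\qquad\tilde e_jf_i-\tilde z_iM_ig_j.$$
Thus $\mathcal R_{4n}=(B_4)^{n-1}\mathcal R_4\subset Q^nS_K$.

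Call a monomial in $\tilde z,\tilde e,\tilde h,f,g$ *good* if its degree in $(f,g)$ is not one. Good monomials lie in $\ker\delta$. Every integer in $[0,4n]$ other than $1$ is a sum of $n$ elements of $\{0,2,3,4\}$. So every good monomial of degree $4n$ is a product of $n$ good quartics, and lies in $Q^nS_K$. This settles degree $4n$.

Every monomial of degree at least five has a good quartic divisor. So every monomial of degree greater than $4n$ is a product of $n-1$ good quartics and a monomial of degree at least five. It therefore lies in $Q^nS_K$. This proves (6).

**The depth.** By (6), there is an isomorphism of $A$-modules
$$S/Q^{(n)}\cong S_{<4n}\oplus\delta(S_{4n}).$$
The Leibniz rule gives
$$\delta(z^\alpha)\in N',\qquad\delta(z^\alpha e_j)=z^\alpha M(\alpha)\nu_j,\qquad\delta((e)^2)=0,\qquad\delta((f,g,h))=aN+bN''.$$
The first two kinds of element have coefficients in $k$. Choose $k$-bases adapted to their spans. Then $\delta(S_{4n})$ is a direct sum of copies of $A$, copies of $aA$, and exactly
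$$\sum_{|\alpha|=4n-1}\operatorname{corank}M(\alpha)$$
copies of the ideal $(a,b)$. The first two kinds of summand have depth two, and the last has depth one. Since $S_+$ is nilpotent modulo $Q^{(n)}$, depth over $S$ equals depth over $A$. This proves the depth formula.

**Standard grading.** The derivation $\delta$, and hence $Q$, is also homogeneous when $f,g,h$ have degree two and $a,b,z,e,\omega,\nu$ have degree one. Let $S'$ be the polynomial ring obtained by adjoining square roots of all the $f_i,g_j,h_j$. Then $QS'$ is homogeneous for the standard grading.

The ring $S'/Q^{(n)}S'$ is finite and free over $S/Q^{(n)}$. So it is $A$-torsion-free and has the same depth. Hence $QS'$ is primary and $(QS')^{(n)}=Q^{(n)}S'$. Replace $(S,Q)$ by $(S',QS')$.

The construction is effective, since $(\ker\delta)_4$ is the kernel of an explicit matrix over $\mathbb Q[a,b]$. ∎

*Proof of Theorem C.* For (1), take $p=q=2$ and
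$$M(\alpha)=\begin{pmatrix}\alpha_1&\alpha_1+\alpha_2+1\\1&\alpha_1\end{pmatrix}.$$
This uses twelve variables. If $|\alpha|=4n-1$, then $\det M(\alpha)=\alpha_1^2-4n$. This vanishes for some such $\alpha$ exactly when $n$ is a square.

For (2), let $\Phi\in\mathbb Z[\alpha_1,\dots,\alpha_{q-1}]$. By Valiant [Va], one can compute a square matrix $M(\alpha)$ with integral affine-linear entries and determinant $\Phi$. Apply Proposition 6.1 with the additional unused variable $\alpha_q$. By adjusting $\alpha_q$, any zero of $\Phi$ can be given total size $4n-1$ for large $n$.

Thus all the rings $S/Q^{(n)}$ are Cohen–Macaulay exactly when $\Phi$ has no zero in $\mathbb N^{q-1}$. This is undecidable by the Davis–Putnam–Robinson–Matiyasevich theorem [Ma]. ∎

## References

- [Cu] S. D. Cutkosky, *The Proj of the Rees algebra of a graded family of ideals*, arXiv preprint, October 2025.
- [CS] S. D. Cutkosky and P. Sarkar, *Analytic spread of filtrations and symbolic algebras*, J. London Math. Soc. 106 (2022).
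- [DM] H. Dao and J. Montaño, *Symbolic analytic spread: upper bounds and applications*, J. Inst. Math. Jussieu 20 (2021); arXiv:1907.07081.
- [DL] J. Denef and L. Lipshitz, *Power series solutions of algebraic differential equations*, Math. Ann. 267 (1984).
- [Du] S. P. Dutta, *Symbolic powers, intersection multiplicity and asymptotic behaviour of Tor*, J. London Math. Soc. 28 (1983).
- [HHT] J. Herzog, L. T. Hoa and N. V. Trung, *Asymptotic linear bounds for the Castelnuovo–Mumford regularity*, Trans. Amer. Math. Soc. 354 (2002).
- [Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.
- [MM] E. Mayr and A. Meyer, *The complexity of the word problems for commutative semigroups and polynomial ideals*, Adv. Math. 46 (1982).
- [Mo] J. Montaño, *The symbolic and divisorial analytic spreads are finite*, arXiv:2608.31155.
- [NT] H. D. Nguyen and N. V. Trung, *Depth functions of symbolic powers of homogeneous ideals*, Invent. Math. 218 (2019); arXiv:1907.06468.
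- [Reg] *The regularity function of symbolic powers of homogeneous ideals*, arXiv:2612.09107.
- [Ro] P. Roberts, *A prime ideal in a polynomial ring whose symbolic blow-up is not Noetherian*, Proc. Amer. Math. Soc. 94 (1985).
- [Va] L. G. Valiant, *Completeness classes in algebra*, Proc. 11th ACM Symposium on Theory of Computing, 1979.
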